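# A dimension-free Komlós–Major–Tusnády theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_k$ be a random walk in $\mathbb R^d$ with centered steps of Euclidean norm at most one. We couple it with the Gaussian walk $W_k$ of the same covariance so that $\mathbb E e^{\langle\theta,S_k-W_k\rangle}\le e^{C|\theta|^2\log 2k}$ for all $k$ and all $|\theta|\le c$. The constants are absolute, and the covariance is arbitrary. This gives the exact worst-case order, $\sqrt{d\log n}+\log n$ for $n\ge d^2$, of the transport distance between the two path laws. It also shows that the empirical distribution function of any law on $\mathbb R^d$ has a Gaussian strong approximation with polylogarithmic error; for $d\ge3$ the best previous error was $n^{1/3+o(1)}$. For every VC class, we show that the optimal coupling error equals the combinatorial discrepancy up to logarithmic factors.

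## 1. Introduction

Blanchet and Murthy [BM] bound an expectation under an intractable model by the worst case over an optimal transport ball around a tractable model. Their main application replaces a compound Poisson process by Brownian motion. The bound is guaranteed only if the ball contains the true model. They estimate the required radius by simulating a one-dimensional Skorokhod embedding, and they give no coupling for their multidimensional example.

The underlying question is the strong approximation problem: how closely can a sum of independent random elements be coupled with its Gaussian limit? All errors below refer to unnormalized sums, so an error of order $\sqrt n$ is trivial.

### 1.1 Previous results

**Random walks.** In dimension one, Komlós, Major and Tusnády [KMT] obtained the optimal error $\log n$. After work of Einmahl [E], Zaitsev [Z] proved this rate in fixed dimension. He normalizes the covariance to the identity, and his constants grow polynomially in $d$.

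For a single sum of vectors in the unit ball, the work of Zhai [Zh], Eldan, Mikulincer and Zhai [EMZ], and Bonis [Bo] led to the optimal bound $W_2\le4\sqrt d$ of Fang, Su, Wang and Wang [FSWW]. Ruan [Ru] found one coupling that controls the mean square error along all covariance eigenvectors. The high-dimensional bounds for whole paths in [MS] and [FSWW] need only finitely many moments, but have errors polynomial in $n$.

**Distribution functions.** For the uniform law on $[0,1]^d$, the error is $\log n$ when $d=1$ [KMT] and at most $\log^2n$ when $d=2$ (Tusnády [Tu]). A preprint of Castelle [Ca] improves the latter to $\log^{3/2}n$. For $d\ge3$ only polynomial bounds were known, such as those of Massart [Ma] and Rio [Ri]. The best I am aware of is $n^{1/3+o(1)}$, due to Dedecker, Merlevède and Rio [DMR]. Beck's lower bound [Be] is $(\log n)^{(d-1)/2}$.

**General classes.** Under regularity assumptions on the distribution, Rio [Ri] obtained the exponent $\frac12-\frac1{2d}$ for VC classes in $\mathbb R^d$ with bounded perimeters; see also [CY]. For an arbitrary distribution and a class of VC dimension $v$, Cattaneo, Masini and Underwood [CMU] obtain the exponent $\frac12-\frac1{4v+6}$.

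### 1.2 New results

Throughout, $c,C$ are positive absolute constants, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Subscripts on constants indicate their dependence.

Call a law on $\mathbb R^d$ *admissible* if it is the law of a finite sum of independent centered vectors, each taking values in a set of diameter at most $2$. Weak limits of such laws, with convergence of covariances, are also called admissible. Examples are centered laws on the unit ball, centered product laws on $[-1,1]^d$, and compensated compound Poisson laws with jumps in the unit ball.

**Theorem 1.** *A random walk $(S_k)$ with an admissible step law can be coupled with the centered Gaussian random walk $(W_k)$ of the same covariance so that*
$$\mathbb E\exp\langle\theta,S_k-W_k\rangle\le\exp\big(C|\theta|^2\log 2k\big)\qquad(k\ge1,\ |\theta|\le c).$$

The case $k=1$ already says that any sum of independent centered vectors in the unit ball differs from a Gaussian vector by an error that is subexponential, with an absolute constant, in every direction.

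**Theorem 2.** *In this coupling, for $n\ge2$, $p\ge1$ and $\ell=p+\log n$,*
$$\Big\|\max_{k\le n,\,j\le d}|(S_k-W_k)_j|\Big\|_p\le C(\ell+\log d),\qquad \Big\|\max_{k\le n}|S_k-W_k|\Big\|_p\le C(\sqrt{d\ell}+\ell).$$
*Conversely, if $n\ge\max(4,d^2)$, there is a centered step law on the unit ball for which every coupling has*
$$\Big\|\max_{k\le n}|S_k-W_k|\Big\|_2\ge c\big(\sqrt{d\log n}+\log n\big).$$

Next let $X_i$ be i.i.d. in $\mathbb R^d$ with distribution function $F$. Put $Z_k(t)=\sum_{i\le k}(\mathbf 1\{X_i\le t\}-F(t))$. Let $\mathbb G_k(t)$ be the Kiefer process, the centered Gaussian process with the same covariance in $(k,t)$.

**Theorem 3.** *Let $n\ge2$.*

*(a) For every $F$ there is a coupling such that, for all $x\ge0$,*
$$\mathbb P\Big(\max_{k\le n}\sup_t|Z_k(t)-\mathbb G_k(t)|>C_d(\log n)^{d}(\log n+x)\Big)\le e^{-x}.$$

*(b) If the first coordinate is independent of the others, as for the uniform law, there is a coupling such that, for all $x\ge0$,*
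$$\mathbb P\Big(\sup_t|Z_n(t)-\mathbb G_n(t)|>C_d(\log n)^{d-1}(\log n+x)\Big)\le e^{-x}.$$

*(c) For the uniform law and $n\ge n_0(d)$, every coupling has $\|\sup_t|Z_n(t)-\mathbb G_n(t)|\|_2\ge c_d(\log n)^{d/2}$.*

Part (b) extends the theorems of Komlós–Major–Tusnády and Tusnády to all dimensions.

Now let $\mathcal C$ be a class of measurable sets with VC dimension $1\le v<\infty$. Define
$$\Delta_n=\sup_{P}\ \sup_{\mathcal C_0\subset\mathcal C\text{ finite}}\ \inf\ \mathbb E\max_{D\in\mathcal C_0}\Big|\sum_{i\le n}\big(\mathbf 1_D(X_i)-P(D)\big)-\mathbb G_n(D)\Big|.$$
The infimum is over couplings of an i.i.d. sample from $P$ with the matching Gaussian vector. Let $\operatorname{disc}(n)$ be the maximum, over sets $\{x_i\}$ of at most $n$ points, of $\min_{\varepsilon_i=\pm1}\max_{D\in\mathcal C}|\sum_i\varepsilon_i\mathbf 1_D(x_i)|$.

**Theorem 4.** *For $n\ge2$,*
$$c_v(\log n)^{-3/2}\operatorname{disc}(n)\le\Delta_n\le C_v(\log n)^2\operatorname{disc}(n).$$

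Matoušek's bound [Mt] then gives $\Delta_n\le C_vn^{1/2-1/(2v)}\log^2n$ for every class with $v\ge2$. For half-spaces in $\mathbb R^d$, $d\ge2$, the results of [A, Mt] give $\Delta_n=n^{1/2-1/(2d)}$ up to logarithms.

Finally, we obtain a radius for the Blanchet–Murthy bound in any dimension, including for heavy-tailed claims.

**Corollary 5.** *Let $Z$ be a compensated compound Poisson process in $\mathbb R^d$ with Lévy measure $\nu$. Let $p\ge2$ and $m_p=(T\int|x|^p\,d\nu)^{1/p}<\infty$. Then $Z$ can be coupled with the Brownian motion $B$ of the same covariance so that*
$$\Big\|\sup_{t\le T}|Z_t-B_t|\Big\|_p\le r:=C(\sqrt{dp}+p)\,m_p .$$
*If the jumps have norm at most $b$, one may instead take $r=Cb(\sqrt{d\ell}+\ell)$, where $\ell=p+\log(1+T\nu(\mathbb R^d))$.*

The Skorokhod metric $d_{J_1}$ is at most the uniform metric. So [BM, Theorem 1] gives, for every bounded upper semicontinuous path functional $f$,
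$$\mathbb Ef(Z)\le\inf_{\lambda\ge0}\Big\{\lambda r^p+\mathbb E\sup_y\big[f(y)-\lambda\, d_{J_1}(B,y)^p\big]\Big\}.$$

I do not claim that the powers of the logarithm in Theorems 3 and 4 are optimal.

### 1.3 Method

We keep the dyadic scheme of [KMT] but replace its quantile coupling, which is one-dimensional. Section 2 couples a randomly signed sum of vectors with a Gaussian vector. Section 3 corrects the random covariances that this produces. Section 4 assembles the path.

Gaussian smoothing combined with Stein identities is used for Wasserstein bounds in [Bo]. The Feynman–Kac energy estimate in Section 2 is a standard device in hydrodynamic limits [KL, JM]. The interpolation in Lemma 7 is a Gaussian version of an argument of Peyre [Pe]. Halving a sample by pairing is standard in discrepancy theory.

We glue couplings along common marginals without further comment.

## 2. Signed sums

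**Proposition 6.** *Let $v_1,\dots,v_m\in\mathbb R^d$ have norm at most $2$, and let $A=\sum_i v_iv_i^\top$. Independent uniform signs $\varepsilon_i$ can be coupled with $G\sim N(0,A)$ so that $R=\sum_i\varepsilon_iv_i$ satisfies*
$$\mathbb E\exp\langle\theta,R-G\rangle\le\exp(C|\theta|^2)\qquad(|\theta|\le c).$$

**Proof.** We construct a diffusion with constant diffusion matrix that runs from a Gaussian law to the law of $R+N(0,I)$. Apart from standard Gaussian noise, the coupling error is the integral of its drift. We choose the drift so that each eigendirection of $A$ contributes mainly during a single time scale.

**Step 1: a scalar function.** Let $z\sim N(0,s)$, let $\varepsilon$ be an independent sign, and put $h=z+\varepsilon s$. Then $\mathbb E[\varepsilon\mid h]=\tanh h$. Define
$$\Phi_s(\varepsilon,z)=\varepsilon-z-(\varepsilon-\tanh h)(\alpha+\beta\tanh^2h).$$
Primes denote derivatives in $z$. We claim that there is an absolute $s_0\in(0,1]$ such that, for $0<s\le s_0$, one can choose $\alpha,\beta\in[-2,2]$ continuously in $s$ with
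$$\mathbb E[\Phi_s\mid\varepsilon]=\mathbb E[\Phi_s'\mid\varepsilon]=\mathbb E[\Phi_s''\mid\varepsilon]=0.\tag{1}$$

Since $\Phi_s(-\varepsilon,-z)=-\Phi_s(\varepsilon,z)$, it suffices to consider $\varepsilon=1$. Put $e_0=1-\tanh$ and $e_1=(1-\tanh)\tanh^2$. The first and third conditions read
$$\begin{pmatrix}\mathbb Ee_0(z+s)&\mathbb Ee_1(z+s)\\ \mathbb Ee_0''(z+s)&\mathbb Ee_1''(z+s)\end{pmatrix}\binom\alpha\beta=\binom10 .$$
The matrix tends to $\operatorname{diag}(1,2)$ as $s\to0$, so the system has the required solution.

For the second condition, note that $\mathbb E[\Phi_sh]=\mathbb E[(\varepsilon-z)h]=0$. Also $\mathbb E[\Phi_s\varepsilon]=0$ by the first condition. Hence $s\,\mathbb E\Phi_s'=\mathbb E[\Phi_sz]=0$. By symmetry $\mathbb E[\Phi_s'\mid\varepsilon]$ does not depend on $\varepsilon$, which proves (1).

The derivatives $\Phi_s',\Phi_s'',\Phi_s'''$ are bounded by an absolute constant.

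**Step 2: interpolation.** After rescaling and restricting to a subspace, assume that $0<|v_i|^2\le s_0$ and that $A$ is invertible. For $t\in[0,1]$ put
$$q=\tfrac{1-t}2,\qquad K=I+qA,\qquad Y=\sqrt t\,R+\Gamma,$$
where $\Gamma\sim N(0,K)$ is independent of the signs. Let $\mu_t$ be the law of $Y$, and let $\partial_i$ be the derivative along $v_i$. For $0<t<1$ set
$$z_i=\sqrt t\,\langle K^{-1}v_i,\Gamma\rangle,\qquad s_i=\operatorname{Var}z_i\le s_0,\qquad \Phi_i=\Phi_{s_i}(\varepsilon_i,z_i).$$

Condition on the signs other than $\varepsilon_i$. Then $h_i=z_i+\varepsilon_is_i$ is a function of $Y$, and Bayes' formula shows that the conditional mean of $\varepsilon_i$ given $Y$ is $\tanh h_i$. Together with Gaussian integration by parts, this gives
$$\mathbb E[\Phi_i\,g(Y)]=\mathbb E[\varepsilon_ig(Y)]-\sqrt t\,\mathbb E\,\partial_ig(Y)$$
for test functions $g$. Therefore
$$\begin{aligned}\frac d{dt}\mathbb Ef(Y)&=\frac1{2\sqrt t}\sum_i\mathbb E[\varepsilon_i\partial_if(Y)]-\frac14\sum_i\mathbb E\,\partial_i^2f(Y)\\&=\frac14\sum_i\mathbb E\,\partial_i^2f(Y)+\frac1{2\sqrt t}\sum_i\mathbb E[\Phi_i\,\partial_if(Y)].\end{aligned}\tag{2}$$

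**Step 3: the drift.** For $k\ge0$, let $P_k$ be the spectral projection of $K$ for $[2^k,2^{k+1})$. The vectors $\Gamma_k=P_k\Gamma$ are independent. With an independent copy $\Gamma'$, put
$$\Gamma^{k,\rho}=\sum_{l>k}\Gamma_l+\rho\Gamma_k+\sqrt{1-\rho^2}\,\Gamma_k'+\sum_{l<k}\Gamma_l',$$
$$c_{ik}=\int_0^1\mathbb E\big[\Phi_{s_i}'\big(\varepsilon_i,\sqrt t\langle K^{-1}v_i,\Gamma^{k,\rho}\rangle\big)\,\big|\,\varepsilon,\Gamma\big]\,d\rho,\qquad w_i=\sum_kc_{ik}P_kv_i .$$

By (1), $\Phi_i$ is the sum over $k$ of the differences $\mathbb E[\Phi_i\mid\varepsilon,\Gamma_{\ge k}]-\mathbb E[\Phi_i\mid\varepsilon,\Gamma_{>k}]$. To the $k$th difference apply the Gaussian covariance identity
$$\operatorname{Cov}\big(f_1(\Gamma_k),f_2(\Gamma_k)\big)=\int_0^1\mathbb E\big\langle K\nabla f_1(\rho\Gamma_k+\sqrt{1-\rho^2}\,\Gamma_k'),\nabla f_2(\Gamma_k)\big\rangle\,d\rho,$$
with all other variables fixed. Summing over $k$ gives
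$$\mathbb E[\Phi_i\,g(Y)]=\sqrt t\;\mathbb E\langle w_i,\nabla g(Y)\rangle.\tag{3}$$

Conditionally on the signs, we claim that
$$|c_{ik}|\le C,\qquad\|c_{ik}\|_p\le C\min(1,p2^{-k})\quad(p\ge2).\tag{4}$$
The integrand defining $c_{ik}$ has the form $\varphi(\zeta)$. Here $\zeta$ is a centered Gaussian variable of variance $\tau\le2^{-k}$, and $\varphi$ is the convolution of $\Phi_{s_i}'$ with $N(0,s_i-\tau)$. Both $\varphi$ and $\varphi''$ are bounded by $C$. By (1), $\mathbb E\varphi(\zeta)=\mathbb E\varphi'(\zeta)=0$. Taylor's formula gives $|\varphi'(0)|\le C\sqrt\tau$ and $|\varphi(0)|\le C\tau$. Thus $|\varphi(\zeta)|\le C\min(1,\tau+\zeta^2)$, which proves (4).

Define
$$b_t(y)=\frac12\sum_i\mathbb E\big[\langle K^{-1}v_i,\Gamma\rangle w_i-\partial_iw_i\,\big|\,Y=y\big],$$
where $\partial_i$ acts on $w_i$ through $\Gamma$. Integration by parts shows that, for compactly supported Lipschitz vector fields $H$,
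$$\mathbb E\langle b_t(Y),H(Y)\rangle=\frac12\sum_i\mathbb E\langle w_i,\partial_iH(Y)\rangle.\tag{5}$$
By (2), (3) and (5), $(\mu_t)$ solves the Fokker–Planck equation for the generator
$$L_t=\tfrac14\sum_i\partial_i^2+\langle b_t,\nabla\rangle .$$

The function $b$ is Borel, and $|b_t(y)|\le C'(1+|y|)$ with $C'$ depending on the $v_i$. The superposition principle [Tr, Theorem 2.5] states that a weakly continuous probability solution of a Fokker–Planck equation with integrable coefficients is the family of marginals of a solution of the martingale problem. So there is a process with
$$dY_t=b_t(Y_t)\,dt+(A/2)^{1/2}\,dB_t,\qquad Y_t\sim\mu_t .\tag{6}$$

**Step 4: a quadratic form inequality.** Fix $|\theta|\le c$. For a compactly supported Lipschitz function $u$, write $u$ for $u(Y)$ and put $\mathcal E=\sum_i\mathbb E(\partial_iu)^2=\mathbb E\langle A\nabla u,\nabla u\rangle$. We prove that
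$$\mathbb E[\langle\theta,b_t(Y)\rangle u^2]\le\tfrac14\mathcal E+\lambda_t\,\mathbb Eu^2,\qquad\text{where }\int_0^1\lambda_t\,dt\le C|\theta|^2 .\tag{7}$$

By (5), the left side equals
$$\sum_i\mathbb E[\langle\theta,w_i\rangle\, u\,\partial_iu]\le\tfrac18\mathcal E+2\,\mathbb E\Big[u^2\sum_i\langle\theta,w_i\rangle^2\Big].$$
Put
$$Q=\sqrt q\,\sum_{k\ge1}\Big(\sum_i\langle P_k\theta,v_i\rangle^2c_{ik}^2\Big)^{1/2}.$$
The triangle inequality in $\ell^2$ and the bound $|c_{i0}|\le C$ give
$$\sum_i\langle\theta,w_i\rangle^2\le C\langle AP_0\theta,\theta\rangle+2Q^2/q .$$

We have $q\sum_i\langle P_k\theta,v_i\rangle^2\le2^{k+1}|P_k\theta|^2$. So by (4) and Minkowski's inequality, conditionally on the signs,
$$\|Q\|_p\le C\sum_{k\ge1}|P_k\theta|\,2^{k/2}\min(1,p2^{-k})\qquad(p\ge2).$$
It follows that $\|Q\|_p\le C|\theta|\sqrt p$. By Cauchy–Schwarz, it also follows that
$$\|Q\|_4^2\le C\kappa,\qquad\kappa:=\sum_{k\ge1}2^{-k/2}|P_k\theta|^2 .$$
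If $c$ is small enough, then
$$\mathbb E[e^{128Q^2}\mid\varepsilon]\le1+128\,\|Q\|_4^2\,\|e^{128Q^2}\|_2\le1+C\kappa .$$

The variable $Q$ does not depend on $\Gamma_0$. Condition on $(\varepsilon,\Gamma_0)$ and apply the entropy inequality
$$\mathbb E[gu^2]\le\operatorname{Ent}(u^2)+\mathbb Eu^2\,\log\mathbb Ee^{g}$$
with $g=128Q^2$. On the range of $I-P_0$ we have $K\preceq2qA$. The Gaussian logarithmic Sobolev inequality therefore bounds the expected conditional entropy by $4q\mathcal E$. We obtain
$$128\,\mathbb E[Q^2u^2]\le4q\,\mathcal E+C\kappa\,\mathbb Eu^2 .$$
Combining these estimates proves the inequality in (7) with
$$\lambda_t=C\langle AP_0\theta,\theta\rangle+C\kappa/q .$$

This is a diagonal quadratic form in an eigenbasis of $A$. The time integral of its coefficient at an eigenvalue $a$ is at most
$$C\int_0^{1/a}a\,dq+C\int_{1/a}^\infty(qa)^{-1/2}\,\frac{dq}q\le C .$$
This proves (7).

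**Step 5: Feynman–Kac.** Let $V_t=\langle\theta,b_t\rangle$. Take a ball $O$ and $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$. Solve
$$\partial_tu+L_tu+V_tu=0\ \text{ in }(0,1)\times O,\qquad u(1,\cdot)=\chi,\qquad u=0\text{ on }\partial O .$$
The second-order coefficients are constant and elliptic, and the others are bounded. Hence a solution exists in $W^{1,2}_p$ for all finite $p$ [LSU, Chapter IV]. The Itô–Krylov formula [Kr, §2.10] gives
$$\int_O u(0,\cdot)\,d\mu_0=\mathbb E\Big[\chi(Y_1)\,e^{\int_0^1V_t(Y_t)\,dt};\ Y\text{ stays in }O\Big].$$

Extend $u$ by zero. Both $u^2$ and its gradient vanish on $\partial O$, and $\mu_t$ has uniformly bounded density. So $u^2$ is a valid test function in the Fokker–Planck equation. By (7), for almost every $t$,
$$\frac d{dt}\int u^2\,d\mu_t=\int\Big(\tfrac12\sum_i(\partial_iu)^2-2V_tu^2\Big)d\mu_t\ge-2\lambda_t\int u^2\,d\mu_t .$$
Thus $\int u(0,\cdot)^2d\mu_0\le\exp(2\int_0^1\lambda_t\,dt)$. Let $O\uparrow\mathbb R^d$ and $\chi\uparrow1$. Cauchy–Schwarz and Fatou's lemma give
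$$\mathbb E\exp\int_0^1\langle\theta,b_t(Y_t)\rangle\,dt\le e^{C|\theta|^2}.$$

Using extra randomness, split $Y_0=\xi+G_0$ into independent parts with laws $N(0,I)$ and $N(0,A/2)$, independently of $B$. Likewise write $Y_1=R+\xi'$ with $\xi'\sim N(0,I)$. Then $G=G_0+(A/2)^{1/2}B_1$ has law $N(0,A)$, and by (6)
$$R-G=\xi-\xi'+\int_0^1b_t(Y_t)\,dt .$$
The coupling does not depend on $\theta$. Hölder's inequality finishes the proof. ∎

## 3. Changing the covariance

Let $B\succeq0$. For $k\in\mathbb Z$, let $\Pi_k$ be its spectral projection for $[2^k,2^{k+1})$. For a symmetric matrix $M$ with range inside that of $B$, define
$$\Lambda(M)=\sum_{j<k}\Pi_jM\Pi_k+\frac12\sum_k\Pi_kM\Pi_k,\qquad\Xi^B_\theta(M)=B^{-1/2}\Lambda(M)^\top\theta .$$
Inverses are taken on the range of $B$. Note that $\Lambda(M)+\Lambda(M)^\top=M$, and that $\Xi^B_\theta(M)$ is linear in $M$ and in $\theta$.

**Lemma 7.** *(i) If $A\succeq0$ has range inside that of $B$, there is a matrix $T=T(A,B)$ with $TBT^\top=A$ such that, for $g\sim N(0,B)$ and all $\theta$,*
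$$\|\langle\theta,Tg-g\rangle\|_2\le2\,|\Xi^B_\theta(A-B)| .$$

*(ii) For each $\theta$ there is a seminorm $\omega$ on the range of $B$ such that $|\Xi^B_\theta(yy^\top)|\le|y|\,\omega(y)$. Moreover, $\sum_a\omega(y_a)^2\le4|\theta|^2$ whenever $\sum_ay_ay_a^\top\preceq B$.*

**Proof.** (i) Work on the range of $B$. Put $B_t=(1-t)B+tA$ and $\Lambda=\Lambda(A-B)$. For $t<1$, solve $\dot T_t=\Lambda B_t^{-1}T_t$ with $T_0=I$. Both $T_tBT_t^\top$ and $B_t$ solve
$$\dot M=\Lambda B_t^{-1}M+MB_t^{-1}\Lambda^\top,\qquad M_0=B,$$
so they are equal. Since $B_t\succeq(1-t)B$,
$$\|\langle\theta,\dot T_tg\rangle\|_2^2=\theta^\top\Lambda B_t^{-1}\Lambda^\top\theta\le\frac{|\Xi^B_\theta(A-B)|^2}{1-t}.$$
Take square roots and integrate. This shows that $T=\lim_{t\uparrow1}T_t$ exists and has the stated properties.

(ii) Put $\theta^{(k)}=\sum_{j<k}\Pi_j\theta+\frac12\Pi_k\theta$ and $\omega(y)^2=\sum_k2^{-k}\langle y,\theta^{(k)}\rangle^2$. Then
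$$\Xi^B_\theta(yy^\top)=\sum_k\langle y,\theta^{(k)}\rangle\,B^{-1/2}\Pi_ky .$$
The summands are orthogonal, which gives the first bound. For the second,
$$\sum_a\omega(y_a)^2\le\sum_k2^{-k}\sum_{j\le k}2^{j+1}|\Pi_j\theta|^2\le4|\theta|^2 .\qquad∎$$

We use Pinelis's inequality [Pi, Theorem 3.5]. Suppose a martingale in Euclidean space starts at zero and its increments are bounded by constants with sum of squares $b^2$. Then its final value $M$ satisfies $\mathbb P(|M|\ge u)\le2e^{-u^2/(2b^2)}$. In particular,
$$\mathbb Ee^{|M|^2}\le e^{8b^2}\qquad(b\le1/2).\tag{8}$$

An *array* $x$ of length $N\ge2$ consists of finitely many rows. Each row is a list $x_1,\dots,x_N$ in $\mathbb R^d$ of diameter at most $2$. Put
$$V(x)=\frac1{N-1}\sum_{\text{rows}}\ \sum_{a<b}(x_a-x_b)(x_a-x_b)^\top=\frac N{N-1}\sum_{\text{rows}}\sum_ay_ay_a^\top,$$
where $y_a$ is $x_a$ minus the mean of its row.

**Lemma 8.** *Let $N$ be even and $B=V(x)$. Let $A$ be either of the following random matrices, with independent choices in different rows.*

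*(i) $A=\sum(x_a-x_b)(x_a-x_b)^\top$, summed over the pairs of a uniform perfect matching of each row.*

*(ii) $A=2V(x')$, where $N\ge4$ and $x'$ consists of a uniform half of each row.*

*Then $\mathbb E\exp\big(|\Xi^B_\theta(A-B)|^2\big)\le e^{C|\theta|^2}$ for $|\theta|\le c$.*

**Proof.** In both cases $\mathbb EA=B$. Put $\omega_a=\omega(y_a)$. By Lemma 7(ii), the sum of $\omega_a^2$ over all entries is at most $4|\theta|^2$. Within a row,
$$\big|\Xi^B_\theta\big((x_a-x_b)(x_a-x_b)^\top\big)\big|\le2(\omega_a+\omega_b).$$
Go through the rows in turn, and through each row in decreasing order of $\omega_a$. At entry $a$, reveal its partner in case (i), or whether it belongs to $x'$ in case (ii). Consider the Doob martingale of $\Xi^B_\theta(A-B)$.

In case (i), the increment is zero if $a$ is already matched. Otherwise let $b,b'$ be two possible partners. Transposing $b$ and $b'$ is a bijection between the corresponding completions of the matching. It changes two pairs, which involve only $a$ and later entries. So the increment has norm at most $C\omega_a$.

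In case (ii), suppose the membership of $a$ is not yet determined. Exchange $a$ with a uniformly chosen later entry $b\notin x'$. This couples the conditional law given $a\in x'$ with the conditional law given $a\notin x'$. It changes $\Xi^B_\theta(A)$ by at most
$$\frac CN\sum_e(\omega_a+\omega_b+2\omega_e)\le C(\omega_a+\bar\omega),$$
where $e$ runs over the row and $\bar\omega$ is the row average.

In both cases the squared increment bounds sum to at most $C|\theta|^2$. Apply (8). ∎

The factorization norm $\gamma_2(M)$ of a matrix is the least $\gamma$ such that $M_{fi}=\langle\theta_f,\phi_i\rangle$ for some vectors with $|\theta_f|\le\gamma$ and $|\phi_i|\le1$. The next lemma is needed only for empirical processes.

**Lemma 9.** *Let $\xi_1,\dots,\xi_n$ be independent random vectors in $\mathbb R^m$ with finitely many values. Suppose every matrix whose columns are $2n$ possible values has $\gamma_2\le\gamma$. Put $\hat A=\sum_i\xi_i\xi_i^\top$. There is a pair $(G,G')$ that is conditionally centered Gaussian given $\xi=(\xi_i)$, with marginal covariances $\hat A$ and $\mathbb E\hat A$, such that*
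$$\|G_f-G_f'\|_p\le C\gamma p\qquad(f\le m,\ p\ge1).$$

**Proof.** Let $\xi'$ be an independent copy of $\xi$, and condition on the unordered pairs $\{\xi_i,\xi_i'\}$. Choose a factorization $\xi_i=\Theta\phi_i$, $\xi_i'=\Theta\phi_i'$ that depends only on these pairs. Here $|\phi_i|,|\phi_i'|\le1$, and the rows $\theta_f$ of $\Theta$ have norm at most $\gamma$.

Put $A=\sum\phi_i\phi_i^\top$, $A'=\sum\phi_i'\phi_i'^\top$ and $B=(A+A')/2$. The matrix $B$ is fixed by the conditioning. The matrix $A-B=B-A'$ is a sum of the matrices $\frac12(\phi_i\phi_i^\top-\phi_i'\phi_i'^\top)$, which carry independent random signs.

For $g\sim N(0,B)$, the pair $(\Theta T(A,B)g,\ \Theta T(A',B)g)$ has marginal covariances $\hat A$ and $\sum\xi_i'\xi_i'^\top$. The $f$th coordinate of its difference has variance
$$\sigma_f^2\le16\,|\Xi^B_{\theta_f}(A-B)|^2 .$$
By Lemma 7(ii) and (8), $\mathbb E\exp(c\sigma_f^2/\gamma^2)\le2$.

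Now average the joint covariance matrix of this pair over $\xi'$, keeping $\xi$ fixed. The result is positive semidefinite, with diagonal blocks $\hat A$ and $\mathbb E\hat A$. Let $(G,G')$ have this conditional covariance. The conditional variance of $G_f-G_f'$ is $\mathbb E[\sigma_f^2\mid\xi]$, which satisfies the same exponential bound by Jensen's inequality. The moment bound follows. ∎

## 4. Proof of Theorem 1

We first treat sampling without replacement.

**Proposition 10.** *Let $x$ be an array of length $N=2^J$. Permute its rows' entries uniformly, independently for different rows, and let $S_k$ be the sum of all entries in the first $k$ columns. Let $W$ be a centered Gaussian walk with step covariance $V(x)/N$. The bridges $S^0_k=S_k-\frac kNS_N$ and $W^0_k=W_k-\frac kNW_N$ can be coupled so that*
$$\mathbb E\exp\langle\theta,S_k^0-W_k^0\rangle\le\exp(C|\theta|^2\log2k)\qquad(1\le k\le N,\ |\theta|\le c).$$

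**Proof.** Let $I$ range over the dyadic subintervals of $(0,N]$ of length at least $2$. Let $H_I$ be the sum of the entries in the left half of $I$ minus the sum in its right half. For $k\in I$, let $a_I(k)$ be the distance from $k$ to the nearer endpoint of $I$, divided by $|I|$. Set $a_I(k)=0$ for $k\notin I$. The Haar expansion gives
$$S_k^0=\sum_Ia_I(k)H_I,\qquad W_k^0=\sum_Ia_I(k)\,|I|^{1/2}g_I,$$
where the $g_I$ are independent with law $N(0,V(x)/N)$.

**Construction.** We start from the $g_I$ and build the permutations from the top down. Each interval $I$ receives an array $x_I$ of length $|I|$ and a matrix $U_I$ that maps $N(0,V(x)/N)$ to $N(0,V(x_I)/|I|)$. At the root these are $x$ and the identity. At an interval $I$, do the following with fresh randomness.

1. Choose a uniform perfect matching of each row of $x_I$, and let $A_I$ be the matrix of Lemma 8(i).
2. Put $\tilde g_I=|I|^{1/2}\,T(A_I,V(x_I))\,U_Ig_I$. Given the earlier levels and the matchings, it has law $N(0,A_I)$.
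3. Apply Proposition 6 to the differences of the matched pairs. Draw the signs from their conditional law given that the Gaussian vector equals $\tilde g_I$.
4. Use each sign to decide which member of its pair goes to the left child and which to the right. Then $H_I$ is the signed sum.
5. For each child $I'$ of length at least $2$, put $U_{I'}=T(2V(x_{I'}),V(x_I))\,U_I$.

Given the earlier levels and the matchings, the signs at a level are independent and uniform. So every row is halved uniformly at every interval, and the final permutations are independent and uniform.

**Error bound.** Fix $k$. Let $I_j$ be the interval of depth $j$ containing $k$, and put $a_j=a_{I_j}(k)$. Since $a_j\le\min(1/2,k/|I_j|)$,
$$\sum_ja_j^2\le C\log2k .$$
Write $\langle\theta,S_k^0-W_k^0\rangle=M_1+M_2$, where
$$M_1=\sum_ja_j\langle\theta,H_{I_j}-\tilde g_{I_j}\rangle,\qquad M_2=\sum_ja_j\langle\theta,\tilde g_{I_j}-|I_j|^{1/2}g_{I_j}\rangle .$$
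Proposition 6 and successive conditioning give $\mathbb Ee^{2M_1}\le\exp(C|\theta|^2\sum_ja_j^2)$.

For $M_2$, put $B_j=V(x_{I_j})$ and
$$\beta_j=|\Xi^{B_j}_\theta(A_{I_j}-B_j)|,\qquad\alpha_j=|\Xi^{B_j}_\theta(2B_{j+1}-B_j)| .$$
Condition on the earlier levels and on the matchings at depth $j$. Then $\langle\theta,\tilde g_{I_j}-|I_j|^{1/2}g_{I_j}\rangle$ is a centered Gaussian variable. Telescope the product of matrices defining $\tilde g_{I_j}$ and apply Lemma 7(i) to each term. Its standard deviation is at most
$$2\beta_j+2\sum_{l<j}2^{-(j-l)/2}\alpha_l .$$
By Cauchy–Schwarz, the total conditional variance of the terms of $M_2$ is at most
$$\mathcal V=C\sum_ja_j^2\beta_j^2+C\sum_l\eta_l\alpha_l^2,\qquad\eta_l=\sum_{j>l}2^{-(j-l)/2}a_j^2 .$$
Here $\eta_l\le C$ and $\sum_l\eta_l\le C\sum_ja_j^2$.

Successive conditioning gives $\mathbb Ee^{4M_2-8\mathcal V}\le1$, and hence $\mathbb Ee^{2M_2}\le(\mathbb Ee^{8\mathcal V})^{1/2}$. Separate the two sums in $\mathcal V$ by Cauchy–Schwarz. In each, apply Lemma 8 one level at a time, conditionally on the earlier levels, with $\theta$ replaced by $Ca_j\theta$ or $C\sqrt{\eta_l}\,\theta$. This gives
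$$\mathbb Ee^{8\mathcal V}\le\exp\Big(C|\theta|^2\sum_ja_j^2\Big).$$
A last application of Cauchy–Schwarz combines $M_1$ and $M_2$. ∎

**Proof of Theorem 1.** Suppose first that the step law is $\mu_1*\dots*\mu_r$, where each $\mu_i$ is centered with support of diameter at most $2$. For $N=2^J$, let row $i$ consist of $N$ points in the support of $\mu_i$, chosen so that their empirical measure converges to $\mu_i$.

As $N\to\infty$, we have $S_N/N\to0$, and $V(x)/N$ tends to the step covariance. Any fixed number of draws without replacement become independent in the limit. So the two bridges of Proposition 10 converge in finite-dimensional distributions to the required walks.

Extend the bridges by zero after time $N$. Their couplings are tight in $(\mathbb R^d\times\mathbb R^d)^{\mathbb N}$. Any limit point satisfies the stated bound, because the exponential is continuous and nonnegative. The same compactness argument covers weak limits of step laws. ∎

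## 5. Proofs of Theorem 2 and Corollary 5

**Upper bounds in Theorem 2.** Put $D_k=S_k-W_k$. For $k\le n$, $|u|\le1$ and $\ell\ge1+\log n$, Theorem 1 gives
$$\|\langle u,D_k\rangle\|_\ell\le C\ell .\tag{9}$$
The $L^\ell$ norm of a maximum of at most $e^\ell$ variables is at most $e$ times the largest of their $L^\ell$ norms. Applying this with $\ell+\log d$ in place of $\ell$ proves the first bound.

For the second, let $g$ be an independent standard Gaussian vector. By (9),
$$c\sqrt\ell\,\big\||D_k|\big\|_\ell\le\|\langle g,D_k\rangle\|_\ell\le C\ell\,\big\||g|\big\|_\ell\le C\ell\sqrt{d+\ell}.$$
Now take the maximum over $k$ in the same way.

**Lower bound in Theorem 2.** We use the following observation. Let $U$ be centered with $\mathbb EU^3\ge c_1\sigma^2$ and $\mathbb EU^4\le C_1\sigma^4$. Let $U'$ be a centered Gaussian variable with the same variance. In every coupling,
$$c_1\sigma^2\le\mathbb E(U^3-U'^3)\le\|U-U'\|_2\,\|U^2+UU'+U'^2\|_2 .$$
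Hence
$$\|U-U'\|_2\ge c\,c_1/\sqrt{C_1}.\tag{10}$$

Let $\zeta$ equal $1$ with probability $1/3$ and $-1/2$ otherwise. Then $\mathbb E\zeta=0$ and $\mathbb E\zeta^3=1/4$. Let each step $X_i$ be an independent copy of $\zeta$ times a uniformly chosen basis vector.

Let $N$ be the largest power of two not exceeding $n$. For a dyadic interval $I\subset(0,N]$, let $\chi_I$ equal $-|I|^{-1/2}$ on its left half and $|I|^{-1/2}$ on its right half. These sequences are orthonormal, and
$$\sum_k\chi_I(k)S_k=|I|^{1/2}\sum_ia_I(i-1)X_i .$$
If $|I|\ge\max(2,d)$, each coordinate of the last sum satisfies the hypotheses of (10) with $\sigma^2=|I|/d$. There are at least $c\log n$ such lengths. By Bessel's inequality,
$$\sum_{k\le N}\mathbb E|S_k-W_k|^2\ge c\sum_{|I|\ge\max(2,d)}d\,|I|\ge cNd\log n .$$
This gives the lower bound $c\sqrt{d\log n}$. It also shows that $\log2k$ in Theorem 1 cannot be replaced by $o(\log k)$.

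The bound $c\log n$ is classical. Take steps $\pm e_1$ and blocks of length $m=\lfloor(\log n)/4\rfloor$. The Gaussian increment over a block exceeds $2m$ with probability at least $cn^{-1/2}m^{-1/2}$. So with probability tending to one, this happens in some block, and then $\max_k|S_k-W_k|\ge m/2$. Bounded $n$ is covered by the first example. Choosing the worse of the two examples completes the proof. ∎

**Proof of Corollary 5.** First suppose the jumps have norm at most $1$. Divide $[0,T]$ into $n=\max(2,\lceil T\nu(\mathbb R^d)\rceil)$ equal intervals. The increments of $Z$ have an admissible law, so Theorem 2 applies on the grid.

Within one interval, $Z$ moves by at most $1$ plus a Poisson variable of mean at most $1$. The Brownian increment has covariance of trace at most $1$. Both oscillations therefore have $L^\ell$ norm at most $C\ell$, and so do their maxima over the $n$ intervals. Scaling gives the statement for bounded jumps.

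In general, split $Z$ and $B$ into independent components according to the size of the jumps. For $j\ge0$, the expected number of jumps with norm in $(2^{-j-1}m_p,2^{-j}m_p]$ is at most $2^{(j+1)p}$. The bounded case couples this component with error at most
$$C2^{-j}(j+1)(\sqrt{dp}+p)\,m_p .$$
These errors are summable.

It remains to treat the jumps larger than $m_p$, for which any coupling will do. Their number $\mathcal N$ is Poisson with mean $\lambda\le1$. Their total compensator is at most $m_p$. The supremum of their Brownian component has $L^p$ norm at most $C\sqrt p\,m_p$. The sum of their norms has $p$th moment at most
$$\lambda^{-1}\,\mathbb E\mathcal N^p\,m_p^p=\mathbb E(\mathcal N+1)^{p-1}m_p^p\le(Cp\,m_p)^p .$$
Couple the components independently and add the errors. ∎

## 6. Empirical processes

### Proof of Theorem 3

By the coordinatewise quantile transformation, randomized at atoms, we may assume that $X_i\in(0,1]^d$ has uniform marginals. This preserves the hypothesis of (b). Choose $N=2^J\in[n,2n)$.

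**Reduction to a grid.** Rounding $t$ down to the grid of mesh $1/N$ changes $\{X\le t\}$ only inside $d$ of the $dN$ coordinate slabs of width $1/N$. Each slab contains on average at most one sample point. By Chernoff's bound, all rounding errors for $Z_k$, $k\le n$, are at most $C_d(\log n+x)$ with probability at least $1-e^{-x}$.

The increments of $\mathbb G_k$ have variance at most $n\sum_j|t_j-t_j'|$. Dudley's bound shows that its expected oscillation on a grid cell is at most $C_d$. Gaussian concentration and a union bound over the cells and over $k$ give the same estimate for $\mathbb G_k$. So it suffices to treat grid points $t$.

**A factorization.** A point of $(0,1]$ lies in $J+1$ dyadic intervals of length at least $1/N$. A grid interval $(0,t]$ is a disjoint union of at most $J+1$ of them. Taking tensor products and rescaling gives, for grid points $t$,
$$\mathbf 1\{y\le t\}=\langle\theta_t,\phi(y)\rangle,\qquad|\phi(y)|\le1,\qquad|\theta_t|\le(J+1)^d .\tag{11}$$

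**(a)** Apply Theorem 1 to the steps $\phi(X_i)-\mathbb E\phi(X_i)$. Markov's inequality and a union bound over the $n(N+1)^d$ pairs $(k,t)$ prove the claim.

**(b)** Write $X_i=(\tau_i,Y_i)$. Let $\xi_i=(\mathbf 1\{Y_i\le y\})_y$, indexed by the grid in dimension $d-1$. By (11), these vectors factor with constant $\gamma=(J+1)^{d-1}$. For $s=k/N$,
$$Z_n(s,\cdot)=\sum_i(\mathbf 1\{\tau_i\le s\}-s)\,\xi_i+s\sum_i(\xi_i-\mathbb E\xi_i).\tag{12}$$

Condition on $\xi$, and apply Proposition 10 to the array with rows $(\phi(Y_i),0,\dots,0)$, $i\le n$. The position of the nonzero entry in row $i$ represents $\lceil N\tau_i\rceil$, and $V(x)=\sum_i\phi(Y_i)\phi(Y_i)^\top$. This couples the first sum in (12) with a Brownian bridge whose covariance matrix is $\hat A=\sum_i\xi_i\xi_i^\top$. Each coordinate of the error has $L^p$ norm at most $C\gamma(p+\log n)$.

Still conditionally on $\xi$, run a Brownian bridge with the joint covariance matrix of Lemma 9. This couples the preceding bridge with a bridge $B^0$ of covariance matrix $\mathbb E\hat A$. The coordinate errors have $L^p$ norm at most $C\gamma p$. The conditional law of $B^0$ does not depend on $\xi$.

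By Theorem 1, couple $\sum_i(\xi_i-\mathbb E\xi_i)$ with its Gaussian counterpart $G$, with coordinate errors at most $C\gamma(p+\log n)$ in $L^p$. Do so independently of the bridges given $\xi$. Then $B^0$ and $G$ are independent, so $B^0(s)+sG$ is Gaussian with covariance
$$n\big(\min(s,s')\,\mathbb E\xi_1\xi_1^\top-ss'\,\mathbb E\xi_1\,\mathbb E\xi_1^\top\big).$$
This is the covariance of $Z_n$. Markov's inequality with $p=C_d(\log n+x)$ and a union bound over the grid prove (b).

**(c)** For a dyadic box $R$, let $\chi_R$ be the $L^2$-normalized tensor Haar function. Then
$$\int\chi_RZ_n=|R|^{1/2}\sum_i\big(a_R(X_i)-\mathbb Ea_R(X_i)\big),$$
where $a_R$ is a product of tent functions of height $1/2$. Its moments are
$$\mathbb Ea_R(X_1)^j=|R|\,\big(2^j(j+1)\big)^{-d}.$$
If $1/n\le|R|\le c_d$, then (10) applies to the sum, with $\sigma^2=n|R|$ and constants depending on $d$. There are at least $c_d(\log n)^d$ shapes of such boxes, and the boxes of each shape have total volume one. Bessel's inequality gives $\mathbb E\int(Z_n-\mathbb G_n)^2\ge c_d(\log n)^d$. ∎

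### Proof of Theorem 4

Let $\gamma(n)$ be the largest value of $\gamma_2$ for an incidence matrix $(\mathbf 1_D(x_i))_{D\in\mathcal C,\,i\le n}$. Repeated rows and columns do not affect $\gamma_2$. By Sauer's lemma there are at most $(n+1)^v$ distinct rows. Placing two factorizations in orthogonal subspaces shows that $\gamma(2n)\le\sqrt2\,\gamma(n)$.

For a matrix $M$, let $\operatorname{herdisc}M$ be the largest discrepancy of a subset of its columns. Let $\operatorname{detlb}M$ be the maximum of $|\det M_0|^{1/k}$ over all $k$ and all $k\times k$ submatrices $M_0$. Matoušek, Nikolov and Talwar [MNT] prove that, if $M$ has $m$ rows,
$$\frac{c\,\operatorname{herdisc}M}{\sqrt{\log2m}}\le\gamma_2(M)\le C\log(2m)\,\min(\operatorname{herdisc}M,\ \operatorname{detlb}M).\tag{13}$$
It therefore suffices to prove
$$c_v\,\gamma(n)/\log n\le\Delta_n\le C_v\,\gamma(n)\log n .$$

**Upper bound.** Fix $P$ and $m$ sets of $\mathcal C$. Let $\psi(x)\in\{0,1\}^m$ be their vector of indicators. Let $Z_n$ now denote the centered sum of $n$ copies of $\psi(X)$, and let $e(n)$ be its optimal expected coupling error in the maximum norm.

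Take independent samples $X_i,X_i'$, $i\le n$, and put $\xi_i=\psi(X_i)-\psi(X_i')$. Selecting one point from each pair by an independent sign produces an i.i.d. sample of size $n$, for which
$$Z_n=\tfrac12Z_{2n}+\tfrac12\sum_i\varepsilon_i\xi_i .$$

Any $2n$ possible values of the $\xi_i$ form a matrix with $\gamma_2\le2\gamma(2n)$. Conditionally on the sample, factor the $\xi_i$ and use Proposition 6 to couple $\sum_i\varepsilon_i\xi_i$ with $N(0,\hat A)$. Then use Lemma 9 to pass to a vector $G'$ with conditional law $N(0,2n\operatorname{Cov}\psi(X))$. Every coordinate of the total error has $L^p$ norm at most $C\gamma(2n)p$.

Couple $Z_{2n}$ optimally with a Gaussian vector $G$, independently of these choices given the sample. Then $G$ and $G'$ are independent, and $(G+G')/2$ has the covariance of $Z_n$. Hence
$$e(n)\le\tfrac12e(2n)+C\gamma(2n)\log2m .$$
Iterate, using $\gamma(2^jn)\le2^{j/2}\gamma(n)$ and the trivial bound $e(n)\le C\sqrt{nm}$. This gives
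$$e(n)\le C\gamma(n)\log2m .\tag{14}$$

For an arbitrary finite subclass, Haussler's theorem [H] provides an $L^1(P)$-net of radius $\delta$ with at most $C_v\delta^{-v}$ members. Apply (14) to a net with $\delta=1/n$. By the same covering bound and Dudley's inequality, replacing each set by its net point changes the Gaussian process by at most $C_v\sqrt{\log n}$ in expected supremum.

For the empirical process the change is at most $1+b$, where $b$ is the expected maximum number of sample points in one of the symmetric differences. These differences have probability at most $1/n$ and have at most $(n+1)^{2v}$ traces on the sample. Symmetrization gives $b\le1+C\sqrt{bv\log n}$, so $b\le Cv\log n$. Since $\gamma(n)\ge1$, the upper bound follows.

**Lower bound.** By (13), there are points $x_0,\dots,x_k$, with $k<n$, and $k+1$ sets whose incidence matrix $M$ satisfies
$$|\det M|^{1/(k+1)}\ge c_v\gamma(n)/\log n .$$
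Suppose $k\ge1$. Subtract the column of $x_0$ from the others and expand the determinant along that column. We find $k$ sets for which $M'=(\mathbf 1_D(x_i)-\mathbf 1_D(x_0))_{D,\,1\le i\le k}$ has $|\det M'|\ge|\det M|/(k+1)$. As $|\det M|\ge1$,
$$|\det M'|^{1/k}\ge\tfrac12|\det M|^{1/(k+1)}\ge c_v\gamma(n)/\log n .$$
If $k=0$, then $|\det M|=1$. In that case use instead two points separated by a set of $\mathcal C$, so that $k=1$ and $M'=(\pm1)$.

Let $P$ give mass $1/2$ to $x_0$ and mass $1/(2k)$ to each of $x_1,\dots,x_k$. Let $\mathbf n\in\mathbb Z^k$ count the sample points at $x_1,\dots,x_k$. On the chosen sets, the empirical process is $M'(\mathbf n-\mathbb E\mathbf n)$. The Gaussian process is $M'g$, where $g\sim N(0,\operatorname{Cov}\mathbf n)$.

We have $\operatorname{Cov}\mathbf n\succeq I/4$. The law $N(0,1/4)$ reduced modulo $1$ has density at most $2$. So $g+\mathbb E\mathbf n$ modulo $\mathbb Z^k$ has density at most $2^k$.

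A coupling error of at most $r$ forces $g+\mathbb E\mathbf n\in\mathbb Z^k+M'^{-1}[-r,r]^k$. This event has probability at most $(4r)^k/|\det M'|$, which is at most $1/2$ for $r=|\det M'|^{1/k}/8$. Hence $\Delta_n\ge r/2\ge c_v\gamma(n)/\log n$. ∎
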